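\documentclass[12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tw}{\widetilde\omega}
\newcommand{\tp}{\widetilde\varphi}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[The Chern-Ricci flow on minimal models of general type]
{Diameter bounds and unexpected limits for the Chern-Ricci flow on minimal models of general type}
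\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform diameter and volume non-collapsing estimates for the normalized Chern-Ricci flow on every compact complex manifold with nef and big canonical bundle, for an arbitrary initial Hermitian metric. If the canonical model has isolated singularities, the flow converges to it in the Gromov-Hausdorff topology, as predicted by the Tosatti-Weinkove conjecture. In general this prediction is false in every dimension $n\ge3$: the torsion of the initial metric can shrink a whole curve of the canonical model to a point. On a large class of threefolds this happens for a generic initial metric, and we determine the limit. The proofs use a logarithmic bound for the potential, a polynomial second order estimate, and Stokes' theorem on thin tubes near the null locus.
\end{abstract}

\maketitle

\section{Introduction}

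On a projective manifold with nef and big canonical bundle, the normalized K\"ahler-Ricci flow produces the canonical model and its singular K\"ahler-Einstein metric. This is a basic case of the analytic Minimal Model Program of Song and Tian \cite{ST17}. Smooth convergence off a subvariety goes back to Tsuji \cite{Tsu88} and Tian--Zhang \cite{TZ06}. Gromov-Hausdorff convergence was obtained in low dimensions in \cite{GSW16,TZ16} and in general by Wang \cite{Wang18}. Lee--Tosatti--Zhang \cite{LTZ26} gave another proof, which also covers collapsing flows.

It is natural to ask whether the same picture holds for Hermitian initial data. Let $X$ be a compact connected complex manifold of dimension $n\ge2$ with $K_X$ nef and big, and let $\omega_0$ be a Hermitian metric. The Chern-Ricci flow
\begin{equation}\label{eq:crf}
\frac{\partial}{\partial s}\tw(s)=-Ric^C(\tw(s)),\qquad \tw(0)=\omega_0,
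\end{equation}
exists for all $s\ge0$ by \cite{TW15}. We normalize it by
\[
\omega_t:=\frac{\tw(s)}{1+s},\qquad t=\log(1+s),
\]
and write $d_t$ for the distance of $\omega_t$. Gill \cite{Gill13} showed that $\omega_t$ converges locally smoothly to a K\"ahler-Einstein metric $\omega_{KE}$ outside the null locus $E$ of $K_X$. We state the conjecture of Tosatti and Weinkove \cite[Conjecture 4.1]{TW22} in the form given in \cite{Sun26a,Sun26b}.

\begin{conjecture}\label{conj}
For every Hermitian metric $\omega_0$:
\begin{enumerate}[\rm(i)]
\item the diameter of $(X,\omega_t)$ is uniformly bounded;
\item $(X,\omega_t)$ converges in the Gromov-Hausdorff topology to a compact metric space;
\item this space is the metric completion of $(X\setminus E,\omega_{KE})$.
\end{enumerate}
\end{conjecture}

The closest earlier results are due to Sun. In \cite{Sun26a} he proved (i) and volume non-collapsing when $\omega_0$ is K\"ahler near $E$, and (ii) and (iii) when in addition $X$ is K\"ahler. In \cite{Sun26b} he proved the whole conjecture for $n=2$. Both papers adapt the Green function method of Guo--Phong--Song--Sturm \cite{GPSS24}, and the hypotheses serve to control the torsion in Green's formula.

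In this paper we prove (i) with no extra hypothesis, and we disprove (iii) in every dimension $n\ge3$.

Let $f:X\to Y$ be the map onto the canonical model. The completion in (iii) is $Y$ with a distance $d_{KE}$ that induces its usual topology (see Section \ref{sec:prelim}). For a pseudo-distance $d$ on $Y$, let $Y/d$ be the associated metric space. Let $\underline d$ be the largest pseudo-distance on $Y$ such that $\underline d\le d_{KE}$ and every connected component of $Y_{\rm sing}$ has diameter zero. Our first result is the following.

\begin{theorem}\label{thm:main}
Let $X^n$ be a compact complex manifold with $K_X$ nef and big, and let $\omega_0$ be any Hermitian metric. There are constants $C,c,\gamma>0$ such that, for all $t\ge0$, $x,x'\in X$ and $0<r\le1$,
\begin{equation}\label{eq:holder}
d_t(x,x')\le C\,d_0(x,x')^\gamma,
\end{equation}
\begin{equation}\label{eq:diamvol}
\diam(X,\omega_t)\le C,\qquad \Vol_{\omega_t}\big(B_{\omega_t}(x,r)\big)\ge c\,r^{2n/\gamma}.
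\end{equation}
Every sequence of times tending to infinity has a subsequence along which $d_t$ converges uniformly to the pull-back of a pseudo-distance $d_\infty$ on $Y$ with
\begin{equation}\label{eq:sandwich}
\underline d\le d_\infty\le d_{KE}.
\end{equation}
Along this subsequence $(X,\omega_t)\to Y/d_\infty$ in the Gromov-Hausdorff topology. If $Y$ has only isolated singularities, then all of Conjecture \ref{conj} holds.
\end{theorem}

The manifold $X$ need not be K\"ahler. For $n=2$ the singularities of $Y$ are isolated, and we recover the main theorem of \cite{Sun26b}.

For K\"ahler initial metrics the upper bound in \eqref{eq:sandwich} is attained. Our second result shows that for Hermitian metrics it can be the lower bound that is attained. Recall that a canonical threefold has a Du Val singularity transversal to a general point of each singular curve. We give the space of Hermitian metrics the $C^\infty$ topology.

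\begin{theorem}\label{thm:collapse}
Let $X$ be a smooth projective threefold with $K_X$ nef and big. Let $\Gamma\subset Y_{\rm sing}$ be an irreducible curve whose transversal type is neither $A_1$ nor $A_2$.
\begin{enumerate}[\rm(1)]
\item For an open dense set of Hermitian metrics $\omega_0$, no subsequential Gromov-Hausdorff limit of $(X,\omega_t)$ as $t\to\infty$ is isometric to $(Y,d_{KE})$.
\item For a residual set of Hermitian metrics $\omega_0$, the $d_t$-diameter of $f^{-1}(\Gamma)$ tends to zero. If no curve of $Y_{\rm sing}$ has type $A_1$ or $A_2$, then for a residual set of $\omega_0$ the flow converges in the Gromov-Hausdorff topology to $Y/\underline d$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:counter}
For every $n\ge3$ there are a projective $n$-fold $X$ with $K_X$ nef and big and a Hermitian metric $\omega_0$ such that $(X,\omega_t)$ converges to a compact metric space that is not homeomorphic to the completion of $(X\setminus E,\omega_{KE})$. The metric $\omega_0$ can be taken arbitrarily $C^\infty$-close to a K\"ahler metric. Thus Conjecture \ref{conj}, as a whole, is true for $n=2$ and false for every $n\ge3$.
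\end{corollary}

There are very simple metrics for which (iii) fails. Let $M$ be the minimal resolution of a quintic surface with one $A_4$ point, and let $\Sigma$ be a curve of genus at least two. For any K\"ahler metrics $\omega_M,\omega_\Sigma$ and any non-constant $a\in C^\infty(\Sigma)$, the metric $e^a\omega_M+\omega_\Sigma$ on $M\times\Sigma$ is such an example.

We now describe the proofs. The first ingredient is an estimate for the potential. Writing $\tw=\omega_0+s\omega_{KE}+dd^cu$, we show that
\[
0\le u\le C\log(2+s).
\]
The maximum principle gives this up to a logarithmic pole along $E$. The pole is removed using the H\"older continuity of the K\"ahler-Einstein potential, which comes from the work of Guo--Ko\l odziej--Song--Sturm \cite{GKSS25}, Lee--Tosatti--Zhang \cite{LTZ26} and Guo--Song--Sturm \cite{GSS26}.

The second ingredient is that $u$ can serve as the barrier in the second order estimate of Tosatti--Weinkove \cite{TW15}. Because $u$ grows only logarithmically, the resulting bound is polynomial in $s$. The two estimates together control the mass of $\omega_t$ on balls of every size, and an argument of Y.~Li \cite{Li21} then gives \eqref{eq:holder}. No Green function is needed.

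The third ingredient explains the collapse. Since $d\omega_t=e^{-t}d\omega_0$, on a threefold we have
\[
2e^{-t}\int\eta\,dh\wedge d\omega_0\wedge\omega_t=\int d\eta\wedge dh\wedge\omega_t^2
\]
for a distance function $h$ and a cutoff function $\eta$. Near a singular curve with transversal singularity $\C^2/\Z_m$, the torsion is concentrated on a tube whose width is $r^{m-1}$ at distance $r$ from the curve. We apply the identity on this tube, with $e^{-t/2}\ll r\ll e^{-t/(m-1)}$. Such scales exist when $m\ge4$. The right side is then negligible, because the tube has very small volume. In the limit we obtain a first order equation which forces $h$ to be constant in certain directions along the curve.

\begin{remark}
Two questions remain open. When $\dim Y_{\rm sing}>0$, we do not know whether assertion (ii) alone holds for every $\omega_0$. We prove subsequential convergence in general, and full convergence in the cases stated above. We also do not decide whether singular curves of type $A_1$ or $A_2$ can be shortened.
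\end{remark}

Section \ref{sec:prelim} collects the facts we need about the canonical model. Section \ref{sec:estimates} contains the potential and second order estimates. We prove the diameter and volume estimates in Section \ref{sec:diam} and complete the proof of Theorem \ref{thm:main} in Section \ref{sec:limits}. Theorem \ref{thm:collapse} and Corollary \ref{cor:counter} are proved in Section \ref{sec:collapse}.

\section{Preliminaries}\label{sec:prelim}

We use $d^c=\frac{\sqrt{-1}}2(\bar\partial-\partial)$, so that $dd^c=\ii\partial\bar\partial$, and $\Delta_\omega=\tr_\omega dd^c$. If $h$ is $1$-Lipschitz for the distance of a Hermitian metric $\omega$, then
\begin{equation}\label{eq:lip}
\ii\partial h\wedge\bar\partial h\le\omega\qquad\text{almost everywhere}.
\end{equation}
Constants $C$ may change from line to line, but do not depend on time.

\subsection{The canonical model}
Since $K_X$ is big, there is a modification $\pi:X'\to X$ with $X'$ smooth and projective. The section ring of the nef and big line bundle $\pi^*K_X$ is the canonical ring of $X'$, which is finitely generated \cite{BCHM10}. Hence $\pi^*K_X$ is semiample \cite[Theorem 2.3.15]{Laz04}, and so is $K_X$. We obtain a bimeromorphic morphism $f:X\to Y$, where $Y$ is projective with canonical singularities, $K_Y$ is ample and $K_X=f^*K_Y$. The null locus $E$ is the union of the positive-dimensional fibers of $f$. As $f$ is crepant, $E=f^{-1}(Y_{\rm sing})$.

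Fix a smooth volume form $\Omega$ with $\chi:=dd^c\log\Omega\ge0$ a multiple of the pull-back of a Fubini-Study form. By \cite{EGZ09} there is a unique bounded $\chi$-plurisubharmonic function $\varphi_{KE}$ with
\[
\omega_{KE}=\chi+dd^c\varphi_{KE},\qquad \omega_{KE}^n=e^{\varphi_{KE}}\Omega ,
\]
and $\omega_{KE}$ is a smooth K\"ahler metric on $X\setminus E$. We use the following known results.

\begin{enumerate}[(A)]
\item \cite[Theorem 1.1]{Gill13} We have $\omega_t\to\omega_{KE}$ in $C^\infty_{\rm loc}(X\setminus E)$. (That Gill's limit is the metric just defined also follows from Proposition \ref{prop:estimates}.)

\item \cite[Theorem 1.1]{CT15}, \cite[Theorem 3.17]{Bou04} There are $A_0>0$ and a quasi-plurisubharmonic function $\psi\le0$, smooth on $X\setminus E$ and tending to $-\infty$ along $E$, such that $\chi+dd^c\psi\ge A_0^{-1}\omega_0$.

\item \cite[Corollary 1.1]{GSS26} The identity of $Y_{\rm reg}$ extends to a homeomorphism from the completion of $(Y_{\rm reg},\omega_{KE})$ to $Y$. This defines $d_{KE}$ on $Y$. For projective $X$ it is due to Song \cite{Song14}.

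\item \cite[Theorem 1.4]{GSS26} Give the powers of $K_X$ the metric $|\cdot|_{KE}$ induced by $\omega_{KE}^n$. There are $\ell\ge1$ and $B>0$ with the following property. Put $L=\ell K_X$ and
\[
\|\sigma\|_k^2=k^n\int_X|\sigma|_{KE}^2\,\omega_{KE}^n,\qquad \sigma\in H^0(X,kL).
\]
If $\{\sigma_i\}$ is an orthonormal basis and $\mathcal B_k=\sum_i|\sigma_i|_{KE}^2$, then $B^{-1}\le\mathcal B_k\le B$ for all $k\ge1$.
\end{enumerate}

\subsection{H\"older continuity of the potential}
For K\"ahler $X$ the next lemma is contained in \cite[Theorem 3.1]{LTZ26}, whose proof follows \cite{GKSS25}. To cover all $X$ we give a short version of their argument, based on (D).

It uses Skoda's division theorem \cite{Sko72} in the following form. Let $F_1,F_2$ be line bundles on the projective manifold $X'$, let $g_i$ be finitely many sections of $F_1$, and let $e^{-\theta}$ be a singular metric on $F_2$ with semipositive curvature. Suppose that $\sigma\in H^0(K_{X'}+(n+2)F_1+F_2)$ and that the right side below is finite. Then $\sigma=\sum g_i\tau_i$ with holomorphic $\tau_i$ such that
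\[
\sum_i\int\frac{|\tau_i|^2e^{-\theta}}{|g|^{2(n+1)}}\le(n+1)\int\frac{|\sigma|^2e^{-\theta}}{|g|^{2(n+2)}} .
\]

\begin{lemma}\label{lem:holderKE}
There is $\alpha\in(0,1)$ such that $\varphi_{KE}\in C^\alpha(X,\omega_0)$.
\end{lemma}

\begin{proof}
Let $|\cdot|_\Omega$ be the smooth metric on the powers of $K_X$ induced by $\Omega$, and let $\nabla$ be its Chern connection. By (D), the functions
\[
\varphi_k:=\frac1{k\ell}\log\sum_i|\sigma_i|^2_\Omega=\varphi_{KE}+\frac1{k\ell}\log\mathcal B_k
\]
are smooth on $X$ and satisfy $|\varphi_k-\varphi_{KE}|\le C/k$. Let $M_k<\infty$ be the supremum of $|\nabla_v\sigma|_{KE}$ over all $\omega_0$-unit $(1,0)$-vectors $v$ and all $\sigma$ with $\|\sigma\|_k=1$. The sum $\sum_i|\nabla_v\sigma_i|^2_{KE}$ is the squared norm of the functional $\sigma\mapsto\nabla_v\sigma$, so it is at most $M_k^2$. By (D) it follows that $|d\varphi_k|_{\omega_0}\le CM_k$.

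Let $k\ge n+3$ and $j=\lfloor(k-1)/(n+2)\rfloor$. Apply Skoda's theorem with $F_1=\pi^*(jL)$, with $\{g_i\}$ an orthonormal basis of $H^0(X,jL)$, and with
\[
F_2=\big(k\ell-(n+2)j\ell-1\big)\pi^*K_X
\]
carrying the metric $|\cdot|_{KE}$. The coefficient is nonnegative, so the curvature is semipositive. Since $B^{-1}\le\mathcal B_j\le B$, every $\sigma\in H^0(X,kL)$ can be written as $\sum g_i\tau_i$ with $\sum\|\tau_i\|_{k-j}^2\le C\|\sigma\|_k^2$, where $C$ is independent of $k$. The Leibniz rule, the Cauchy-Schwarz inequality and (D) give
\[
M_k\le C(M_j+M_{k-j}).
\]
Both $j$ and $k-j$ are at most $\vartheta k$ for a fixed $\vartheta<1$. By induction $M_k\le Ck^{N}$ for some $N$. Thus
\[
|\varphi_{KE}(x)-\varphi_{KE}(x')|\le Ck^{-1}+Ck^Nd_0(x,x')
\]
for all $k\ge1$. Choosing $k$ comparable to $d_0(x,x')^{-1/(N+1)}$ proves the lemma.
\end{proof}

\section{Potential and second order estimates}\label{sec:estimates}

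In this section we work with the unnormalized flow \eqref{eq:crf}. Dots denote $s$-derivatives, and $\Box=\partial_s-\Delta_{\tw}$. We have $\tw=\omega_0+s\chi+dd^c\tp$, where
\[
\dot\tp=\log\frac{\tw^n}{\Omega},\qquad\tp(0)=0.
\]
Set
\[
u:=\tp-s\varphi_{KE}-n(s\log s-s).
\]
The functions $u$ and $s\dot u$ are continuous on $X\times[0,\infty)$ and vanish at $s=0$. On $(X\setminus E)\times(0,\infty)$ they are smooth, and
\begin{equation}\label{eq:u}
\tw=\omega_0+s\omega_{KE}+dd^cu,\qquad \dot u=\log\frac{\tw^n}{(s\omega_{KE})^n}.
\end{equation}
If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $s\omega_{KE}$ with respect to $\tw$, then
\[
\mathcal E:=\dot u-n+\tr_{\tw}(s\omega_{KE})=\sum_i(\lambda_i-1-\log\lambda_i)\ge0 .
\]
From \eqref{eq:u} we get $\Box\dot u=\tr_{\tw}\omega_{KE}-n/s$, and
\begin{equation}\label{eq:box}
\Box u=\mathcal E+\tr_{\tw}\omega_0,\qquad \Box(s\dot u)=\mathcal E .
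\end{equation}
As in \cite{Tsu88,TZ06}, we use multiples of $\psi$ to keep extremal points away from $E$.

\begin{lemma}\label{lem:C0}
On $X\times[0,\infty)$ we have $0\le s\dot u\le u\le C\log(2+s)$.
\end{lemma}

\begin{proof}
Fix $s_0>0$. For $s\le s_0$ we have $\Box(-\psi)\ge-\tr_{\tw}\chi\ge-C_{s_0}$ on $X\setminus E$. For $\delta>0$, the function
\[
s\dot u-\delta\psi+\delta(C_{s_0}+1)s
\]
is therefore a strict supersolution, and it tends to $+\infty$ along $E$. Its minimum is attained at $s=0$, so it is nonnegative. Letting $\delta\to0$ gives $s\dot u\ge0$.

The function $u-s\dot u=\tp+ns-s\dot\tp$ is smooth on $X$, and $\Box(u-s\dot u)=\tr_{\tw}\omega_0>0$ by \eqref{eq:box} and continuity. Hence $s\dot u\le u$.

For the upper bound put $\Psi=A_0(\psi-\varphi_{KE})$. By (B), $\omega_0\le A_0\omega_{KE}+dd^c\Psi$ on $X\setminus E$, so
\[
\tw\le(s+A_0)\omega_{KE}+dd^c(u+\Psi).
\]
At a spatial maximum of $u+\Psi$, which lies outside $E$, it follows that $\dot u\le n\log(1+A_0/s)$. Hence
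\[
u+\Psi-n\int_0^s\log(1+A_0/\sigma)\,d\sigma-\delta s
\]
attains its maximum over $X\times[0,s_0]$ at $s=0$. Letting $\delta\to0$ and $s_0\to\infty$, we find
\begin{equation}\label{eq:weak}
u\le C\log(2+s)-A_0\psi .
\end{equation}

It remains to remove the pole. We work in a fixed finite atlas, and write $[\,\cdot\,]_{x,\rho}$ for the average over the Euclidean ball $B(x,\rho)$, where $\rho\le\rho_0<1/2$. Since $dd^c\tp\ge-C(1+s)\omega_0$, the sub-mean value inequality gives
\[
\tp(x)\le[\tp]_{x,\rho}+C(1+s)\rho^2.
\]
By Lemma \ref{lem:holderKE},
\[
u(x)\le[u]_{x,\rho}+C(1+s)\rho^\alpha .
\]
The function $e^{-c\psi}$ is integrable for some $c>0$, so Jensen's inequality yields $[-\psi]_{x,\rho}\le C\log(1/\rho)$. Inserting \eqref{eq:weak}, we obtain
\[
u(x)\le C\log(2+s)+C\log(1/\rho)+C(1+s)\rho^\alpha .
\]
Now take $\rho=\rho_0(2+s)^{-1/\alpha}$.
\end{proof}

\begin{lemma}\label{lem:C2}
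There is $N\ge1$ such that $\tr_{\omega_0}\tw\le C(2+s)^N$.
\end{lemma}

\begin{proof}
Put $S=\tr_{\omega_0}\tw$ and $\Lambda=\tr_{\tw}\omega_0$. By \cite[Proposition 3.1]{TW15} with reference metric $\omega_0$, at any point where $S\ge1$ we have
\[
\Box\log S\le C\Lambda+\frac2{S^2}\operatorname{Re}\big(\widetilde g^{\,k\bar q}(T_0)^p_{kp}\,\partial_{\bar q}S\big).
\]
Here $T_0$ is the torsion of $\omega_0$, and $C$ depends only on $\omega_0$. Thus, for some $C_0=C_0(\omega_0)$,
\begin{equation}\label{eq:TW}
\Box\log S\le C_0\Lambda+\frac{C_0}{S}\,|\partial\log S|_{\tw}\,\Lambda^{1/2}.
\end{equation}

Let $\delta>0$ be so small that $\delta\chi\le\omega_0/2$, and put $v=u-\delta\psi\ge0$. By \eqref{eq:box}, $\Box v\ge\Lambda/2$ on $X\setminus E$. Following Phong--Sturm \cite{PS10} and \cite{TW15}, consider
\[
Q=\log S-Av+\frac1{1+v},\qquad A=2C_0+2 .
\]
The maximum of $Q$ over $X\times[0,s_0]$ is attained outside $E$. If $s=0$ or $S\le1$ at that point, then $Q\le\log n+1$. Otherwise we have there $\partial\log S=(A+(1+v)^{-2})\partial v$, and so $|\partial\log S|_{\tw}\le2A|\partial v|_{\tw}$. By \eqref{eq:TW} and Young's inequality,
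\begin{align*}
0\le\Box Q&\le C_0\Lambda+\frac{2AC_0}{S}|\partial v|_{\tw}\Lambda^{1/2}-\frac A2\Lambda-\frac{2|\partial v|_{\tw}^2}{(1+v)^3}\\
&\le\Big(\frac{A^2C_0^2(1+v)^3}{S^2}-1\Big)\Lambda .
\end{align*}
Hence $S\le AC_0(1+v)^{3/2}$ at the maximum point. Since $v\ge0$, this bounds $Q$ from above independently of $\delta$ and $s_0$. Letting $\delta\to0$, we get $S\le Ce^{Au}$, and Lemma \ref{lem:C0} finishes the proof.
\end{proof}

We restate these estimates for the normalized flow.

\begin{proposition}\label{prop:estimates}
With $\phi_t=e^{-t}u$, we have
\begin{equation}\label{eq:decomp}
\omega_t=(1-e^{-t})\omega_{KE}+e^{-t}\omega_0+dd^c\phi_t,\qquad 0\le\phi_t\le C(1+t)e^{-t},
\end{equation}
and, for all $t\ge0$,
\begin{equation}\label{eq:volC2}
C^{-1}\Omega\le\omega_t^n\le C\Omega,\qquad \omega_t\le Ce^{Nt}\omega_0,\qquad d\omega_t=e^{-t}d\omega_0 .
\end{equation}
\end{proposition}

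\begin{proof}
We have $\omega_t^n=(1-e^{-t})^ne^{\dot u+\varphi_{KE}}\Omega$, and $0\le\dot u\le C$ for $s\ge1$ by Lemma \ref{lem:C0}. This gives the volume form bounds, which are clear for $s\le1$. The rest follows directly from \eqref{eq:u} and Lemmas \ref{lem:C0} and \ref{lem:C2}.
\end{proof}

\section{Proof of the diameter and volume estimates}\label{sec:diam}

We work in a fixed finite atlas and denote the Euclidean K\"ahler form of a chart by $\beta$.

\begin{lemma}\label{lem:mass}
Let $2\gamma=\min\{\alpha,1/(2N)\}$. For all $t\ge0$ and all coordinate balls $B_\rho$ of sufficiently small radius $\rho$,
\[
\int_{B_\rho}\omega_t\wedge\beta^{n-1}\le C\rho^{2n-2+2\gamma}.
\]
\end{lemma}

\begin{proof}
If $e^{Nt}\le\rho^{-1}$, then \eqref{eq:volC2} bounds the integral by $C\rho^{2n-1}$.

Suppose instead that $e^{Nt}>\rho^{-1}$. By \eqref{eq:decomp} we have $\omega_t\le C\beta+dd^c\varphi_t$, where $\varphi_t=(1-e^{-t})\varphi_{KE}+\phi_t$ is smooth. Lemma \ref{lem:holderKE} and \eqref{eq:decomp} give
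\[
\operatorname{osc}_{B_{2\rho}}\varphi_t\le C\rho^\alpha+Ce^{-t/2}\le C\rho^{2\gamma}.
\]
Choose a cutoff function $\kappa\ge0$ supported in $B_{2\rho}$, equal to $1$ on $B_\rho$, with $|dd^c\kappa|\le C\rho^{-2}$. Then
\[
\int_{B_\rho}\omega_t\wedge\beta^{n-1}\le C\rho^{2n}+\int\big(\varphi_t-\inf_{B_{2\rho}}\varphi_t\big)\,dd^c\kappa\wedge\beta^{n-1}\le C\rho^{2n-2+2\gamma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:holder} and \eqref{eq:diamvol}]
We argue as in \cite[Theorem 4.1]{Li21}. Let $h=d_t(x,\cdot)$. By \eqref{eq:lip} and Lemma \ref{lem:mass},
\[
\int_{B_\rho}|dh|_\beta^2\,\beta^n\le C\rho^{2n-2+2\gamma}
\]
on all small coordinate balls. Morrey's theorem \cite[Theorem 7.19]{GT01} bounds the $C^\gamma$ seminorm of $h$ on small balls, and hence on $X$, independently of $t$ and $x$. This proves \eqref{eq:holder} and the diameter bound.

By \eqref{eq:holder}, $B_{\omega_t}(x,r)$ contains the $\omega_0$-ball with center $x$ and radius $(r/C)^{1/\gamma}$. Since $\omega_t^n\ge C^{-1}\Omega$, the volume estimate follows.
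\end{proof}

\section{The Gromov-Hausdorff limits}\label{sec:limits}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
By \eqref{eq:holder} and the triangle inequality, the functions $d_t$ are bounded and equicontinuous on $X\times X$. Thus any sequence $t_j\to\infty$ has a subsequence along which they converge uniformly to a continuous pseudo-distance $d_\infty$. Uniform convergence implies Gromov-Hausdorff convergence to $X/d_\infty$.

Applying (A) to curves in $X\setminus E$, we get
\[
d_\infty(x,x')\le d_{KE}(f(x),f(x'))
\]
for $x,x'\notin E$. By (C) and continuity this holds on all of $X\times X$. In particular $d_\infty$ descends to $Y$, and $d_\infty\le d_{KE}$.

For the lower bound, fix $q\in Y$ and let $h=\underline d(q,\cdot)$. This function is $1$-Lipschitz for $d_{KE}$ and takes finitely many values on $Y_{\rm sing}$. Given $\delta>0$, choose a $1$-Lipschitz function $\theta:\mathbb R\to\mathbb R$ that is constant near each of these values and satisfies $|\theta-\mathrm{id}|\le\delta$. Then $\theta\circ h\circ f$ is locally constant outside a compact subset of $X\setminus E$. By (A) it is $(1+o(1))$-Lipschitz for $d_t$ as $t\to\infty$. Hence $\underline d(q,q')\le d_\infty(q,q')+2\delta$ for all $q'\in Y$, which proves \eqref{eq:sandwich}.

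If $Y_{\rm sing}$ is finite, then $\underline d=d_{KE}$. All subsequential limits then coincide, and $(X,\omega_t)\to(Y,d_{KE})$.
\end{proof}

We call any $d_\infty$ obtained in this way a \emph{limit pseudo-distance}. Every subsequential Gromov-Hausdorff limit of the flow has the form $Y/d_\infty$.

\begin{lemma}\label{lem:limits}
Let $d_\infty$ be a limit pseudo-distance.
\begin{enumerate}[\rm(1)]
\item If $d_\infty\ne d_{KE}$, then $Y/d_\infty$ is not isometric to $(Y,d_{KE})$.
\item If every connected component of $Y_{\rm sing}$ has $d_\infty$-diameter zero, then $d_\infty=\underline d$.
\item As a topological space, $Y/\underline d$ is obtained from $Y$ by contracting each connected component of $Y_{\rm sing}$ to a point.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection $(Y,d_{KE})\to Y/d_\infty$ is surjective and $1$-Lipschitz. A surjective $1$-Lipschitz self-map of a compact metric space is an isometry \cite[Theorem 1.6.15]{BBI01}, and (1) follows. Part (2) follows from \eqref{eq:sandwich} and the maximality of $\underline d$.

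For (3), let $Z$ be a regular point or a component of $Y_{\rm sing}$. For small $\delta>0$, the function $\min\{\delta,d_{KE}(Z,\cdot)\}$ is $1$-Lipschitz and constant on each component of $Y_{\rm sing}$. It is therefore $1$-Lipschitz for $\underline d$, so $\underline d$ separates $Z$ from every other point. The natural map from the topological quotient to $Y/\underline d$ is thus a continuous bijection from a compact space to a Hausdorff space.
\end{proof}

\section{Collapse of singular curves on threefolds}\label{sec:collapse}

Let $X$ and $\Gamma$ be as in Theorem \ref{thm:collapse}.

\subsection{Coordinates near the curve}
Outside a finite set, each point of $\Gamma$ has a neighborhood in $Y$ of the form $(U/G)\times D_w$ \cite[Corollary 1.14]{Reid80}. Here $U\subset\C^2$ is a ball about $0$, $D_w\subset\C$ is a disc with coordinate $w$, and $G\subset SU(2)$ is finite. A Du Val singularity has a unique crepant resolution. So, after enlarging the finite set, we may assume that over this neighborhood $f$ is the product of the minimal resolution of $U/G$ with the identity of $D_w$. We use one further known result.

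\begin{enumerate}[(A)]\setcounter{enumi}{4}
\item The pull-back of $\omega_{KE}$ to $U\times D_w$ extends to a smooth K\"ahler metric. See \cite{LT19} and \cite[Introduction]{GPP25}.
\end{enumerate}

By assumption $G$ is neither $\Z_2$ nor $\Z_3$, so it contains an element of order at least $4$. Choose unitary coordinates $(x_1,x_2)$ that diagonalize this element. The stabilizer in $G$ of the line $\{x_2=0\}$ is then generated by $\operatorname{diag}(\zeta,\zeta^{-1})$, where $\zeta$ is a primitive $m$-th root of unity and
\[
m\ge4 .
\]
The functions
\begin{equation}\label{eq:chart}
y=x_1^m,\qquad z=x_2/x_1^{m-1}
\end{equation}
are coordinates on the minimal resolution near a point $y=z=0$, and the exceptional set there is $\{y=0\}$. For $G=\Z_m$ this is the first toric chart of the $A_{m-1}$ resolution. If $G$ is not cyclic, the minimal resolutions of $\C^2/G$ and $\C^2/\Z_m$ are those of $\mathrm{Bl}_0\C^2/G$ and $\mathrm{Bl}_0\C^2/\Z_m$. These two spaces agree near the point given by the line $\{x_2=0\}$, so the same chart can be used.

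Thus $(y,z,w)$ are coordinates on $X$, with $z$ in a small disc $D_z$ about $0$. Let $\Theta$ be the restriction of $\omega_0$ to the surface $\{y=0\}=D_z\times D_w$. We can write uniquely
\[
d\Theta=b_z\wedge\ii dz\wedge d\bar z+b'\wedge\ii dw\wedge d\bar w ,
\]
where $b'$ involves only $dz,d\bar z$, and $b_z$ is a real $1$-form on $D_w$ depending smoothly on $z\in D_z$. We identify $D_w$ with an open subset of $\Gamma$.

\subsection{An equation for limit distance functions}
The next proposition is the heart of the proof.

\begin{proposition}\label{prop:key}
Let $d_\infty$ be a limit pseudo-distance, let $q\in Y$, and let $h$ be the restriction of $d_\infty(q,\cdot)$ to $D_w$. Then $h$ is locally Lipschitz, and at almost every point of $D_w$,
\[
dh\wedge b_z=0\qquad\text{for all }z\in D_z .
\]
\end{proposition}

\begin{proof}
The Lipschitz bound follows from $d_\infty\le d_{KE}$ and (E). Let $t\to\infty$ along the sequence that defines $d_\infty$, and put
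\[
\eps=e^{-t},\qquad\delta=(1+t)\eps,\qquad r=\eps^{2/5}.
\]
Since $m\ge4$,
\begin{equation}\label{eq:scales}
\eps\le\delta=o(r^2),\qquad r^{m-1}=o(\eps).
\end{equation}
Let $P=\{|\xi-1|<\frac12\}\times D_z\times D_w$, with Euclidean form $\beta$. For large $t$, define a local biholomorphism
\[
\iota_t:P\to X\setminus E,\qquad (\xi,z,w)\mapsto(y,z,w)=((r\xi)^m,z,w).
\]
In the orbifold chart it is given by $x_1=r\xi$ and $x_2=(r\xi)^{m-1}z$. We pull back all forms and functions by $\iota_t$ without changing the notation, and we write $\omega=\omega_t$ and $\phi=\phi_t$. All estimates below are on fixed relatively compact subsets of $P$. Unless indicated otherwise, norms are taken with respect to $\beta$.

\smallskip
\textbf{Step 1: the forms on $P$.}
The function $y$ and its derivatives on $P$ are $O(r^m)$. Together with \eqref{eq:volC2} this gives
\begin{equation}\label{eq:forms}
\omega_0=\Theta+O(r^m),\qquad d\omega_0=d\Theta+O(r^m),\qquad\omega^3\le Cr^{2m}\beta^3 .
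\end{equation}

By (E), $\omega_{KE}$ has a smooth $G$-invariant potential on $U\times D_w$. Expand it in $x$ at $x=0$. Invariance under $\operatorname{diag}(\zeta,\zeta^{-1})$ excludes the linear terms and the terms $x_1^2$ and $\bar x_1^2$. Every other quadratic term except $|x_1|^2$ contains a factor $x_2$ or $\bar x_2$, which is $O(r^{m-1})$. Hence
\begin{equation}\label{eq:KEexp}
\omega_{KE}=\omega_D+dd^c\Phi,\qquad\Phi=r^2\lambda(w)|\xi|^2+O(r^3)\quad\text{in }C^2.
\end{equation}
Here $\omega_D$ is a fixed K\"ahler form on $D_w$, and $\lambda$ is a fixed smooth positive function. By \eqref{eq:decomp},
\begin{equation}\label{eq:omegaP}
\omega=(1-\eps)(\omega_D+dd^c\Phi)+\eps\omega_0+dd^c\phi,\qquad0\le\phi\le C\delta .
\end{equation}

\smallskip
\textbf{Step 2: mass and gradient bounds.}
We claim that for each compact $K\subset P$,
\begin{equation}\label{eq:masses}
\int_K\omega\wedge\beta^2\le C,\qquad\int_K\omega_{\xi\bar\xi}\,\beta^3\le Cr^2,\qquad\int_K\omega^2\wedge\beta\le Cr^2 .
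\end{equation}
These are inequalities of Chern-Levine-Nirenberg type. Put
\[
v=(1-\eps)\Phi+C\eps(|\xi|^2+|z|^2+|w|^2)+\phi,\qquad\omega'=(1-\eps)\omega_D+dd^cv .
\]
For $C$ large, $\omega'$ is a closed form with $\omega'\ge\omega$, and $|v|\le Cr^2$ by \eqref{eq:scales}. Let $\kappa\ge0$ be a cutoff function equal to $1$ on $K$. Integrating by parts against $\kappa$ gives the first two bounds for $\omega'$, since $\omega'_{\xi\bar\xi}=v_{\xi\bar\xi}$. As $\omega_D^2=0$, we also have
\[
\int\kappa\,\omega'^2\wedge\beta=\int v\,dd^c\kappa\wedge\big(\omega'+(1-\eps)\omega_D\big)\wedge\beta\le Cr^2 ,
\]
by the first bound on the support of $\kappa$. This proves \eqref{eq:masses}.

Choose $\tilde q\in f^{-1}(q)$ and put $h_t=d_t(\tilde q,\cdot)\circ\iota_t$. By \eqref{eq:lip} and \eqref{eq:masses},
\begin{equation}\label{eq:gradh}
\|dh_t\|_{L^2(K)}\le C,\qquad\|\partial_\xi h_t\|_{L^2(K)}\le Cr .
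\end{equation}
The distances $d_t$ converge uniformly on $X\times X$, and $\iota_t(\xi,z,w)$ tends to the point $(0,z,w)$, which lies over $w\in\Gamma$. Hence $h_t\to h(w)$ locally uniformly on $P$. By \eqref{eq:gradh}, $dh_t\to dh$ weakly in $L^2_{\rm loc}$.

Since $\omega>0$, \eqref{eq:omegaP} gives $\phi_{\xi\bar\xi}\ge-Cr^2$. As $0\le\phi\le C\delta$,
\[
2|\partial_\xi\phi|^2=(\phi^2)_{\xi\bar\xi}-2\phi\,\phi_{\xi\bar\xi}\le(\phi^2)_{\xi\bar\xi}+C\delta r^2 .
\]
Integration against $\kappa$ bounds $\|\partial_\xi\phi\|^2_{L^2(K)}$ by $C\delta^2+C\delta r^2$. The same argument applies in the $z$ and $w$ directions, using $dd^c\phi\ge-C\beta$. Thus
\begin{equation}\label{eq:gradphi}
\|d\phi\|_{L^2(K)}\le C\delta^{1/2},\qquad\|\partial_\xi\phi\|_{L^2(K)}\le Cr\delta^{1/2}.
\end{equation}

\smallskip
\textbf{Step 3: Stokes' theorem.}
Fix a real function $\eta\in C_c^\infty(P)$ with support $K$, and set
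\[
J=\int_P\eta\,dh_t\wedge d\omega_0\wedge\omega .
\]
We have $d(\omega^2)=2\eps\,d\omega_0\wedge\omega$. Stokes' theorem, which applies to the Lipschitz function $h_t$, gives
\[
2\eps J=\int_Pd\eta\wedge dh_t\wedge\omega^2 .
\]
Now $|dh_t|_\omega\le1$ and $|d\eta|_\omega^2\,\omega^3\le C\,\omega^2\wedge\beta$. By the Cauchy-Schwarz inequality, \eqref{eq:forms} and \eqref{eq:masses},
\[
2\eps|J|\le C\int_K|d\eta|_\omega\,\omega^3\le C\Big(\int_K\omega^3\Big)^{1/2}\Big(\int_K\omega^2\wedge\beta\Big)^{1/2}\le Cr^{m+1}.
\]
In view of \eqref{eq:scales},
\begin{equation}\label{eq:Jsmall}
J=o(r^2).
\end{equation}

\smallskip
\textbf{Step 4: the leading term of $J$.}
We insert \eqref{eq:omegaP} into the definition of $J$ and treat the four terms in turn.

The $5$-form $d\Theta\wedge\omega_D$ is pulled back from $D_z\times D_w$, so it vanishes. By \eqref{eq:forms} and \eqref{eq:gradh}, the term containing $\omega_D$ is $O(r^m)$. The term containing $\eps\omega_0$ is $O(\eps)$. Both are $o(r^2)$.

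Since $dh_t\wedge d\omega_0$ is closed, the term containing $dd^c\phi$ equals
\[
-\int_Pd\eta\wedge dh_t\wedge d\omega_0\wedge d^c\phi=-\int_Pd\eta\wedge dh_t\wedge d\Theta\wedge d^c\phi+O(r^m).
\]
The form $d\Theta$ contains neither $d\xi$ nor $d\bar\xi$, and $d\eta$ supplies at most one of them in each monomial. So at least one of them comes from $dh_t$ or from $d^c\phi$. By \eqref{eq:gradh} and \eqref{eq:gradphi}, the last integral is bounded by
\[
C\big(\|\partial_\xi h_t\|_{L^2(K)}\|d\phi\|_{L^2(K)}+\|dh_t\|_{L^2(K)}\|\partial_\xi\phi\|_{L^2(K)}\big)\le Cr\delta^{1/2}=o(r^2).
\]

Finally, by \eqref{eq:forms}, \eqref{eq:KEexp} and the weak convergence of $dh_t$, the term containing $dd^c\Phi$ is
\[
r^2\int_P\eta\,dh\wedge d\Theta\wedge dd^c\big(\lambda|\xi|^2\big)+o(r^2).
\]
Since $h$ depends only on $w$, we have $dh\wedge d\Theta=dh\wedge b_z\wedge\ii dz\wedge d\bar z$. Comparing with \eqref{eq:Jsmall}, we conclude that
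\[
\int_P\eta\,\lambda\;dh\wedge b_z\wedge\ii dz\wedge d\bar z\wedge\ii d\xi\wedge d\bar\xi=0 .
\]
As $\eta$ is arbitrary and $\lambda>0$, we get $dh\wedge b_z=0$ for almost every $(z,w)$. The proposition follows from Fubini's theorem and the continuity of $b_z$ in $z$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:collapse} and Corollary \ref{cor:counter}}

\begin{proof}[Proof of Theorem \ref{thm:collapse}]
(1) Fix one chart as above and a point $w_0\in D_w$. The covector $b_0(w_0)$ depends linearly and continuously on $\omega_0$. It is changed by $\operatorname{Re}(c\,dw)$ if we add to $\omega_0$ a form that equals $\operatorname{Re}(cw)\ii dz\wedge d\bar z$ near $(0,0,w_0)$. Hence the condition $b_0(w_0)\ne0$ defines an open dense set of Hermitian metrics.

For such a metric, the integral curves of $\ker b_0$ foliate a neighborhood of $w_0$. Let $d_\infty$ be any limit pseudo-distance and apply Proposition \ref{prop:key} with $q=w_0$. In a flow box, the Lipschitz function $h$ is constant on almost every leaf, and hence on every leaf by continuity. So $d_\infty(w_0,\cdot)$ vanishes on an arc through $w_0$, and $d_\infty\ne d_{KE}$. Lemma \ref{lem:limits}(1) gives the conclusion.

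(2) Let $\Gamma^\circ$ be the complement in $\Gamma$ of the finite set excluded above. Cover $\Gamma^\circ$ by the interiors of countably many compact discs $K_i$, each contained in a chart $D_w$. Let $\mathcal U_i$ be the set of Hermitian metrics such that, for every $w\in K_i$, the covectors $b_z(w)$, $z\in D_z$, span the real cotangent plane. This set is open, by the compactness of $K_i$.

To see that it is dense, fix distinct points $z_1,\dots,z_4\in D_z$. Choose functions $\kappa_j$ with compact support in the chart $(y,z,w)$ such that $\kappa_j=\delta_{jk}$ near $\{0\}\times\{z_k\}\times K_i$. For small $c=(c_1,\dots,c_4)\in\C^4$, consider the Hermitian metric
\[
\omega_0+\sum_{j=1}^4\kappa_j\operatorname{Re}(c_jw)\,\ii dz\wedge d\bar z .
\]
On $K_i$ this replaces $b_{z_j}$ by $b_{z_j}+\operatorname{Re}(c_j\,dw)$. Four covectors in a plane fail to span it exactly when they have the form $a_1e,\dots,a_4e$, with $e$ a unit covector and $a\in\mathbb R^4$. The values of $c$ for which this happens at some $w\in K_i$ therefore lie in the image of a smooth map of $(e,a,w)$. This is a map from a $7$-dimensional manifold to $\C^4=\mathbb R^8$, so its image has measure zero. Thus $\mathcal U_i$ is dense, and $\bigcap_i\mathcal U_i$ is residual.

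Let $\omega_0\in\bigcap_i\mathcal U_i$, and let $d_\infty$ be any limit pseudo-distance. By Proposition \ref{prop:key}, for each $q$ the function $d_\infty(q,\cdot)$ is locally constant on $\Gamma^\circ$. Since $\Gamma^\circ$ is connected and dense in $\Gamma$, the curve $\Gamma$ has $d_\infty$-diameter zero. This holds for every subsequential limit, so the $d_t$-diameter of $f^{-1}(\Gamma)$ tends to zero.

Suppose finally that no curve of $Y_{\rm sing}$ has type $A_1$ or $A_2$. Intersect the residual sets obtained for these finitely many curves. For $\omega_0$ in the intersection, every connected component of $Y_{\rm sing}$ has $d_\infty$-diameter zero. By Lemma \ref{lem:limits}(2) every limit pseudo-distance equals $\underline d$, and the flow converges to $Y/\underline d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:counter}]
Consider the quintic surface
\[
\overline M=\{Z_0^3Z_1Z_2+Z_1^5+Z_2^5+Z_3^5=0\}\subset\mathbb P^3 .
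\]
At a singular point we have $Z_3=0$, $Z_0Z_1Z_2=0$ and
\[
Z_0^3Z_2+5Z_1^4=Z_0^3Z_1+5Z_2^4=0.
\]
So the only singular point is $p=[1:0:0:0]$. By the Morse lemma in the variables $Z_1,Z_2$, it has type $A_4$, that is, it is isomorphic to $\C^2/\Z_5$. As $K_{\overline M}=\mathcal O(1)$, the minimal resolution $M$ has nef and big canonical bundle, and its canonical model is $\overline M$.

Let $\Sigma$ be a curve of genus at least two, and let $X=M\times\Sigma$. Then $Y=\overline M\times\Sigma$, and $Y_{\rm sing}=\{p\}\times\Sigma$ has type $A_4$. By Theorem \ref{thm:collapse}(2) and Baire's theorem, there are Hermitian metrics arbitrarily close to any given K\"ahler metric for which the flow converges to $Y/\underline d$.

For $n\ge3$, let $W$ be a product of $n-3$ curves of genus at least two, with its metric $\omega_W$ satisfying $Ric(\omega_W)=-\omega_W$. The normalized flow on $X\times W$ starting at $\omega_0+\omega_W$ is $\omega_t+\omega_W$, and it converges to $(Y/\underline d)\times W$. The completion in Conjecture \ref{conj} is $Y\times W$.

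These two spaces are not homeomorphic. The local homology of $Y\times W$ has $5$-torsion at each point of $\{p\}\times\Sigma\times W$. So the points at which $Y\times W$ is not a topological manifold form a manifold of real dimension $2n-4$. By Lemma \ref{lem:limits}(3), the corresponding subset of $(Y/\underline d)\times W$ is contained in a copy of $W$, which has real dimension $2n-6$. The statement for $n=2$ follows from Theorem \ref{thm:main} or from \cite{Sun26b}.
\end{proof}

\begin{remark}
For the metric $\omega_0=e^a\omega_M+\omega_\Sigma$ of the introduction, $b_z$ is a positive multiple of $da$. The proof of Theorem \ref{thm:collapse}(1) shows that every regular level curve of $a$ in $\{p\}\times\Sigma$ is contracted to a point in every limit. In particular the parabolic Schwarz inequality $\omega_t\ge c\chi$ of the K\"ahler-Ricci flow fails for the Chern-Ricci flow, since it would force $d_\infty$ to separate the points of $Y$.
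\end{remark}

\begin{remark}
In these examples $\omega_{KE}$ is the product of the orbifold K\"ahler-Einstein metric of $\overline M$ \cite{Kob85} with a hyperbolic metric. Statements (C) and (E) and Lemma \ref{lem:holderKE} then follow directly from smoothness in the orbifold charts. Thus Corollary \ref{cor:counter} does not depend on \cite{GSS26} or \cite{GPP25}.
\end{remark}

\end{document}
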